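\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newcommand{\p}[1]{\mathbb{P}^{#1}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\calm}{\mathcal{M}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\calv}{\mathcal{V}}
\newcommand{\bT}{\mathbf{T}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ev}{ev}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mthm}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Connectedness of Gieseker moduli spaces via terminal sheaves}
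\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-empty Gieseker moduli space of rank $r$ sheaves on $\p3$ with $c_1\equiv0,\pm1\pmod r$ is rationally chain connected, with no condition on $c_2$ or $c_3$. This extends Hartshorne's connectedness theorem on $\p3$ to sheaves of any rank with trivial determinant, and to all sheaves of rank at most $3$. The proof rests on a result valid for every Chern character of positive rank on every $\p n$: each connected component of the moduli space contains a sheaf that is balanced on a general line and, if the slope is positive, has a nonzero section.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hartshorne's connectedness theorem \cite{Har66} says that two subschemes of $\p n$ with the same Hilbert polynomial are joined by a chain of rational curves in the Hilbert scheme. Pardue \cite{Par} later obtained a version for graded submodules of a free module. Up to a twist, stable sheaves of rank $1$ are ideal sheaves, so one asks whether the Gieseker moduli space $\calg_{\p n}(v)$ of semistable sheaves with Chern character $v$ is also connected in higher rank.

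On $\p2$ these spaces are irreducible \cite{DLP}. On $\p3$ they may have many irreducible components, and connectedness has been established for special classes. In rank $2$, these include the Chern classes $(0,2,0)$ in \cite{JMT}, $(-1,2,0)$ and $(-1,2,2)$ in \cite{AJT}, those with maximal $c_3$ in \cite{Sch1}, $(-1,c_2,c_2^2-2)$ in \cite{AJO}, and $(-1,1,c_3)$ in \cite{ABJR}, where the general question is described as open. Jardim and Mu \cite{JM} proposed to carry connectedness from the Hilbert scheme to the rank $2$ moduli space across the walls for stable pairs, and did so for the walls defined by $0$-dimensional schemes.

Our goal is to prove connectedness by a method that works in arbitrary rank. The ground field $\kappa$ is algebraically closed of characteristic $0$.

\begin{mthm}[Theorems \ref{thm:plus} and \ref{thm:main}]
Let $v$ be a class of rank $r\ge1$ on $\p3$ with $c_1(v)\equiv 0,1$ or $-1\pmod r$. If $\calg_{\p3}(v)$ is non-empty, then it is rationally chain connected, hence connected. For $c_1(v)\equiv1\pmod r$, the same holds on $\p n$ for every $n\ge2$.
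\end{mthm}

The congruence is automatic for $r\le3$. In particular, this answers the question that motivates \cite{JM}, as well as its analogue in rank $3$. We make no claim for other residues; the first case left out is $r=4$, $c_1=2$.

The main obstacle in higher rank is the restriction to a general line. The Grauert--M\"ulich theorem \cite[Chapter 3]{HL} only bounds the gaps between consecutive degrees in the splitting type, and sheaves fixed by a Borel subgroup, such as the symmetric powers of the tangent bundle, can have arbitrarily long splitting types. Our second result removes this obstacle for all classes. Recall that $\bigoplus\calo_{\p1}(a_i)$ is \emph{balanced} if $|a_i-a_j|\le1$ for all $i,j$.

\begin{mthm}[Theorem \ref{thm:general}]
Let $v$ be any class of positive rank on $\p n$, $n\geq 2$. Every point of $\calg_{\p n}(v)$ is joined by a chain of rational curves to a sheaf $E$ such that
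\begin{itemize}
\item $E$ is balanced on a general line;
\item $H^0(E)\ne0$ if $\mu(E)>0$, and $H^0(E^\vee)\ne0$ if $\mu(E)<0$.
\end{itemize}
\end{mthm}

Thus, for a class with slope in $(-1,0]$, every connected component contains a sheaf with $H^0(E(1))\neq0$; compare the discussion of the choice of twist in \cite[Section 4]{JM}.

Both theorems come from the study of Borel-fixed points of least weight for a $\mathbb G_m$-action, whose stable summands we call \emph{terminal}. The use of Borel-fixed points and distractions is due to Hartshorne and Pardue, and the idea of detecting components by minima of a $\mathbb G_m$-action is Hitchin's \cite{Hit}. The new ingredient is a larger supply of unobstructed deformations: we perturb multiplication by one variable by an operator commuting with all the other variables. On a terminal sheaf, those deformations that would lower the weight must be trivial, and this produces many maps $E\to E(1)$.

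Here is the plan. Section \ref{sec:terminal} introduces terminal sheaves, and Section \ref{sec:lines} proves Main Theorem 2. In Section \ref{sec:small}, we show that terminal sheaves on $\p3$ with $|c_1|\le1$ are modifications of a trivial bundle along a plane. Section \ref{sec:planar} connects these modifications to each other, and Section \ref{sec:ex} works out some classes of low rank.

\section{Terminal sheaves}\label{sec:terminal}

This section fixes notation and shows that every connected component contains a direct sum of terminal sheaves.

Stability means Gieseker stability, $P_E$ is the Hilbert polynomial of $E$, and $E(y)$ is its fibre at a point $y$. We use the following facts from \cite[Chapters 2 and 4]{HL}. Stability and semistability are open conditions. The scheme $\calg(v)=\calg_{\p n}(v)$ is projective, its closed points are the polystable sheaves, and its tangent space at a stable sheaf $E$ is $\Ext^1(E,E)$.

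\subsection{Chains of rational curves}

Two points of a projective scheme are in the same \emph{chain class} if they are joined by a chain of images of $\p1$. The scheme is \emph{rationally chain connected} if it has a single chain class. By restricting to lines, one sees that a morphism from an open subset of an affine space has its image in a single chain class.

\begin{lemma}\label{lem:rcc}
\begin{enumerate}
\item Let $X$ be projective and rationally chain connected, and let $\mathcal F$ be a coherent sheaf all of whose fibres have dimension at least $m$. Then the Grassmannian of rank $m$ quotients of $\mathcal F$ is rationally chain connected.
\item If $G$ is a sheaf of positive rank on $\p n$, then the Quot scheme of its subsheaves of a given finite colength is rationally chain connected.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the fibres are non-empty Grassmannians. Every map $\p1\to X$ lifts at the generic point, hence everywhere by properness. For (2), let $X_l$ parameterize flags $G=G_0\supset\dots\supset G_l$ with quotients of length $1$. Then $X_{l+1}$ is the projectivization of the universal sheaf $G_l$ on $X_l\times\p n$. By (1), each $X_l$ is rationally chain connected, and it surjects onto the Quot scheme.
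\end{proof}

Connectedness of Quot schemes of points is also treated in \cite{ABJR}.

\subsection{Fixed points of least weight}

Set $S=\kappa[x_0,\dots,x_n]$ and $S'=\kappa[x_0,x_2,\dots,x_n]$, and define
\[
H=\{x_0=0\},\quad \Lambda=\{x_0=x_1=0\},\quad p=[1:0:\dots:0],\quad q=[0:1:0:\dots:0].
\]
Let $L$ be the line through $p$ and $q$. A linear substitution $g$ of the variables takes a sheaf $E$ to the sheaf $gE$ obtained by applying $g$ to a presentation matrix. We use the following groups of substitutions:
\begin{itemize}
\item the Borel group $B$, given by $x_i\mapsto\sum_{j\le i}b_{ij}x_j$;
\item its subgroup $U$, given by $x_0\mapsto x_0$ and $x_i\mapsto x_i+b_ix_0$ for $i\ge1$;
\item the one-parameter subgroup $\lambda(t)\colon x_0\mapsto t^{-1}x_0$, fixing the other variables.
\end{itemize}
Every $B$-invariant closed set of codimension at least $2$ lies in $\Lambda$, and $B$ is transitive on the lines disjoint from $\Lambda$. So a $B$-invariant torsion-free sheaf is locally free outside $\Lambda$, and its splitting type on $L$ is the generic one.

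\begin{definition}
A flat family $\{E_c\}_{c\in\A^1}$ is \emph{descending} if there is $j\ge1$ such that $\lambda(t)E_c\simeq E_{t^{-j}c}$ for all $t$ and $c$. A stable sheaf $E$ is \emph{terminal} if $gE\simeq E$ for all $g\in B$, and every descending family with $E_0=E$ has $E_c\simeq E$ for all $c$.
\end{definition}

If $E_0$ is stable, then so are all members of a descending family, by openness. If $E_0$ is terminal, the classifying map is constant, so the Kodaira--Spencer class of the family at $c=0$ vanishes.

\begin{proposition}\label{prop:exist}
Every chain class of $\calg(v)$ contains a direct sum of terminal sheaves.
\end{proposition}

\begin{proof}
The group $GL_{n+1}$ acts on the polarized Quot scheme used to construct $\calg(v)$, and commutes with the group by which one divides. Hence there is an equivariant embedding of $\calg(v)$ in the space of lines of a representation $V$. Write $V=\bigoplus V_w$, where $\lambda(t)$ acts on $V_w$ by $t^w$. Each $\lambda$-fixed point then has a weight $w$. If $y$ is not fixed, then $\lim_{t\to0}\lambda(t)y$ has smaller weight than $\lim_{t\to\infty}\lambda(t)y$, and both limits are in the chain class of $y$.

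Let $Z$ be the non-empty set of fixed points of least weight in the given chain class. Suppose that $f\colon\A^1\to\calg(v)$ satisfies $f(0)\in Z$ and $\lambda(t)f(c)=f(t^{-j}c)$, with $j\ge1$. Then $f(0)=\lim_{t\to\infty}\lambda(t)f(1)$, so $f$ is constant. Applied to the orbits of one-parameter subgroups of $U$, this shows that $U$ fixes $Z$ pointwise. Since $B$ is generated by $U$ and the centralizer of $\lambda$ in $B$, it preserves $Z$.

Choose connected normal subgroups $1=B_0\subset\dots\subset B_k=B$ with quotients $\mathbb G_a$ or $\mathbb G_m$. If $y\in Z$ is fixed by $B_i$, the limit at infinity of its $B_{i+1}/B_i$-orbit lies in $Z$ and is fixed by $B_{i+1}$. So $Z$ contains a $B$-fixed polystable sheaf. As $B$ is connected, it fixes each stable summand. A descending family of one summand, added to the other summands, gives a map $f$ as above. Hence each summand is terminal.
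\end{proof}

\subsection{Deforming the multiplication by \texorpdfstring{$x_1$}{x1}}

Let $E$ be terminal. Since $E$ is simple, the pairs formed by $g\in B$ and an isomorphism $gE\simeq E$ make up a central extension of $B$ by $\mathbb G_m$. This is a connected solvable algebraic group, so the identity character of $\mathbb G_m$ extends to it, and the extension splits. We fix the resulting $B$-linearization of $E$.

The diagonal torus gives the module $N=\bigoplus_kH^0(E(k))$ a grading by \emph{$x_0$-degree} and a grading by \emph{$x_1$-degree}, besides the usual degree $k$. The same holds for all spaces naturally attached to $E$. Let $N_{\le a}$ be the part of $N$ of $x_1$-degree at most $a$. Let $1_a$ and $1_{>a}$ be the projections onto the parts of $x_1$-degree equal to $a$ and greater than $a$.

\begin{lemma}\label{lem:xi}
Let $\delta\colon N\to N$ be $S'$-linear, of degree $1$ and of $x_0$-degree $j\ge1$. Assume that $\delta(N_{\le a})\subset N_{\le a}$ for $a\gg0$. Then
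\[
\delta=\xi x_1-x_1\xi
\]
for some $S'$-linear map $\xi\colon N\to N$ of degree $0$ and of $x_0$-degree $j$.
\end{lemma}

\begin{proof}
Make $N[c]$ a graded $S[c]$-module by letting $x_1$ act as $x_1+c\delta$. For $a\gg0$ we have $N_{\le a+1}[c]=N_{\le a}[c]+(x_1+c\delta)N_{\le a}[c]$, and $N_{\le a}$ is finite over $S'$. So this module is finitely generated. Its graded pieces are free over $\kappa[c]$, so it defines a flat family. The family is descending because $\lambda(t)\delta\lambda(t)^{-1}=t^{-j}\delta$.

The Kodaira--Spencer class therefore vanishes. Taking sections of all twists, we see that $N[c]/(c^2)\to N$ has a graded $S$-linear splitting $s\mapsto s+c\,\xi(s)$. Its linearity says that $\xi$ is $S'$-linear and $\delta+x_1\xi=\xi x_1$. Now replace $\xi$ by its component of $x_0$-degree $j$.
\end{proof}

For $\delta=x_01_a$, this family is a distraction in the sense of \cite{Har66,Par}.

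\section{Splitting types and sections}\label{sec:lines}

Throughout this section, $E$ is a terminal sheaf on $\p n$ of arbitrary rank and slope. We first restrict it to the lines through $p$, and then to the lines through $q$.

\subsection{The generic splitting type}

Let $\calh\subset\Hom(E,E(1))$ be the sum of the components of positive $x_0$-degree. It contains $x_0$. It is $B$-stable, because elements of $B$ do not lower the $x_0$-degree. Put
\[
\Phi=\{(\phi/x_0)(p)\mid\phi\in\calh\}\subset\End(E(p)).
\]
The stabilizer $B_p$ of $p$ acts on $E(p)$ and normalizes $\Phi$. Let $B_L\subset B$ be the stabilizer of $L$. Let $U'\subset B_p$ be the group of substitutions fixing $x_0,x_1$ and sending $x_i$ to $x_i+b_ix_1$ for $i\ge2$. Then $B_p=U'\cdot(B_p\cap B_L)$.

\begin{lemma}\label{lem:Phi}
We have $g\Phi=\Phi g=\Phi$ for all $g\in U'$.
\end{lemma}

\begin{proof}
Let $\phi\in\calh$ be homogeneous for the $x_0$-degree, and let $a\in\mathbb Z$. Apply Lemma \ref{lem:xi} to $\delta=\phi1_a$, and set $\psi=\phi1_{>a}-x_1\xi$. Since $1_{>a}x_1-x_11_{>a}=x_11_a$, we get
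\[
\psi x_1-x_1\psi=x_1\phi1_a-x_1\delta=0 .
\]
Thus $\psi$ is $S$-linear, and $\psi\in\calh$. The fibre $E(p)$ is a piece of large degree of $N/(x_1,\dots,x_n)N$, so $\psi(p)=\phi(p)1_{>a}$. Hence $\Phi1_{>a}\subset\Phi$ for all $a$.

The substitution $\nu(t)\colon x_1\mapsto tx_1$ acts on $E(p)$ as a linear combination of the $1_{>a}$. So the subgroup $\{g\in B_p\mid\Phi g=\Phi\}$ contains $\nu(t)$. This subgroup is normal, because $B_p$ normalizes $\Phi$. Every element of $U'$ is the commutator of $\nu(2)$ with an element of $U'$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:balanced}
A terminal sheaf is balanced on a general line.
\end{proposition}

\begin{proof}
Let $a$ and $b$ be the largest and the smallest degree in the splitting of $E|_L$. Let $K\subset E|_L$ be the sum of the summands of degree $a$, and let $A_L\subset E|_L$ be the saturation of the image of
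\[
\calh\otimes K(-1)\longrightarrow E|_L .
\]
The bundle $A_L(1-a)$ is generically generated by sections, and $A_L\supset K$ because $x_0\in\calh$. Hence $\mu(A_L)>a-1$. The displayed map is $B_L$-equivariant, and $B_L$ is transitive on $L\setminus\{q\}$. So the map has constant rank there, and $A_L(p)=\Phi K(p)$.

This subspace of $E(p)$ is stable under $B_p\cap B_L$ by construction, and under $U'$ by Lemma \ref{lem:Phi}. It is therefore $B_p$-stable, and defines a $B$-stable subbundle of $E$ on the open orbit $\p n\setminus H=B/B_p$. Let $A\subset E$ be its saturated extension. The sheaf $E/A$ is $B$-invariant and torsion-free, hence locally free along $L$. Now $A|_L$ and $A_L$ are $B_L$-stable subbundles of $E|_L$ with the same fibre at $p$, so they coincide. Since $E$ is $\mu$-semistable,
\[
\mu(E)\ge\mu(A)=\mu(A_L)>a-1 .
\]
The transposes of the elements of $\calh$ also satisfy Lemma \ref{lem:Phi}, so the same argument applies to $E^\vee$. It gives $\mu(E)<b+1$. Thus $a-b\le1$.
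\end{proof}

\subsection{Projection from a point}\label{subsec:proj}

Let $\sigma\colon Y\to\p n$ be the blow-up of $q$, and let $D$ be the exceptional divisor, with equation $z$. Projection from $q$ is a $\p1$-bundle $\pi\colon Y\to P=\Proj S'$, with section $D$ and homogeneous fibre coordinates $z,x_1$. We have $\sigma^*\calo(1)=\calo(D)\otimes\pi^*\calo(1)$ and $\omega_\pi=\calo(-2D)\otimes\pi^*\calo(-1)$. Put
\[
F=\sigma^*E,\qquad W=E(q),\qquad \caln=R\pi_*F(-D),\qquad \calm=R\pi_*F .
\]
Multiplication by $z$ and by $x_1$ gives maps $\alpha\colon\caln\to\calm$ and $\beta\colon\caln(-1)\to\calm$. Restriction to $D$, and the resolution of the diagonal divisor in $Y\times_PY$, give exact triangles
\begin{gather}
\caln\xrightarrow{\ \alpha\ }\calm\xrightarrow{\ \ev\ }W\otimes\calo_P\xrightarrow{\ I\ }\caln[1],\label{eq:tri1}\\
\pi^*(\caln(-1))(-D)\xrightarrow{\ u\ }\pi^*\calm\xrightarrow{\ \rho\ }F\xrightarrow{\ \partial\ }\pi^*(\caln(-1))(-D)[1],\label{eq:tri2}
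\end{gather}
where $u=x_1\alpha-z\beta$. Set $J=\ev\circ\beta$, so that $IJ=0$. The letters $I,J$ are those of the ADHM description of framed bundles \cite{Don}, of which this is a relative form. Everything is equivariant for the torus, and we give $z$ degree zero.

\begin{lemma}\label{lem:proj}
Suppose that $\Hom(\caln(-1),\caln)$ has a nonzero element of positive $x_0$-degree. Then $E$ or $E^\vee$ has a nonzero section vanishing at $q$.
\end{lemma}

\begin{proof}
Choose such an element $\delta$, homogeneous for both gradings, with the least possible $x_1$-degree.

\emph{Step 1.} Put $u'=z\alpha\delta$, take the cone of $u+cu'$ on $Y\times\A^1$, and apply $R\sigma_*$. We obtain a family of perfect complexes with $E_0=E$ and $\lambda(t)E_c\simeq E_{t^{-j}c}$, where $j$ is the $x_0$-degree of $\delta$. It is a flat family of sheaves near $c=0$, hence everywhere. So it is descending, and its Kodaira--Spencer class vanishes. Since $E$ is locally free at $q$, we have $\Ext^1(E,E)=\Ext^1(F,F)$, and this class is $\pm(\rho u')[1]\circ\partial$.

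It follows that $\rho u'$ factors through $u$. By adjunction, $\rho u'=\rho\,\xi'u$ with $\xi'\in\End(\calm)$. By \eqref{eq:tri2} and the full faithfulness of $\pi^*$, we then have $u'=\xi'u-u\xi$ with $\xi\in\End(\caln)$. Comparing the coefficients of $x_1$ and $z$ gives
\begin{equation}\label{eq:cob}
\xi'\alpha=\alpha\xi,\qquad \alpha\delta=\beta\xi-\xi'\beta .
\end{equation}
We may take $\xi$ and $\xi'$ homogeneous, of $x_0$-degree $j$ and of $x_1$-degree one less than that of $\delta$.

\emph{Step 2.} We claim that $\xi=0$. By the choice of $\delta$, we have $x_i\xi=0$ for all $i\ge2$. By Proposition \ref{prop:balanced}, the degrees of $E|_L$ are all $\ge0$ or all $\le0$. In both cases, $\caln$ is a vector bundle placed in a single degree near the point $o=\{x_2=\dots=x_n=0\}\in P$, whose fibre is $L$. The sheaf $\pi_*F(-D)$ is torsion-free. In the first case $R^1\pi_*F(-D)$ is torsion, and in the second case $\pi_*F(-D)=0$. Hence $R\mathcal Hom(\caln,\caln)$ has no cohomology in negative degrees, and $\xi$ is just a section of the sheaf $\mathcal Ext^0(\caln,\caln)$. This section is supported at $o$, where that sheaf is locally free. The claim follows.

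\emph{Step 3.} Now $\xi'\alpha=0$, so $\xi'=\zeta\circ\ev$ for some $\zeta\colon W\otimes\calo_P\to\calm$. We view $\zeta$ as a linear map $W\to H^0(E)$. By \eqref{eq:cob}, $\alpha\delta=-\zeta J$. Composing with $\ev$ gives $\eta J=0$, where $\eta\in\End(W)$ is defined by $\eta(w)=\zeta(w)(q)$. So $J$ factors through $\ker\eta\otimes\calo_P$.

Assume that no nonzero section of $E$ vanishes at $q$. Then $\zeta$ kills $\ker\eta$, so $\alpha\delta=0$. By \eqref{eq:tri1}, $\delta$ factors through $W\otimes\calo_P[-1]$. Relative duality now gives
\[
0\ne\Hom(\caln(-1),\calo_P[-1])=\Hom(F,\calo_Y(-D)),
\]
which is the space of sections of $E^\vee$ vanishing at $q$.
\end{proof}

\begin{theorem}\label{thm:general}
A terminal sheaf $E$ with $\mu(E)>0$ has a nonzero section vanishing at $q$; if $\mu(E)<0$, then $E^\vee$ has one. Consequently, every chain class of $\calg_{\p n}(v)$ contains a sheaf with the properties listed in Main Theorem 2.
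\end{theorem}

\begin{proof}
The complex $\caln$ has rank $c_1(E)\neq0$, so $x_0\in\Hom(\caln(-1),\caln)$ is nonzero and Lemma \ref{lem:proj} applies. If $\mu(E)>0$, then $E^\vee$ has degrees $\le0$ on a general line through $q$, by Proposition \ref{prop:balanced}. So no nonzero section of $E^\vee$ vanishes at $q$. The case $\mu(E)<0$ is symmetric. The last claim follows from Propositions \ref{prop:exist} and \ref{prop:balanced}, since a sum of balanced bundles of equal slope is balanced.
\end{proof}

\begin{corollary}
A stable sheaf on $\p n$ of rank at least $2$ with $c_1=0$ is never an isolated point of its moduli space. In particular, it is not rigid.
\end{corollary}

\begin{proof}
An isolated stable sheaf is $GL_{n+1}$-invariant, hence locally free with the same splitting on all lines. By Theorem \ref{thm:general} this splitting is trivial. A bundle that is trivial on all lines is trivial \cite[Theorem I.3.2.1]{OSS}, contradicting stability.
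\end{proof}

\section{Terminal sheaves with small first Chern class}\label{sec:small}

We now describe the terminal sheaves with $c_1=1$, $-1$ and $0$, in this order. In the first two cases, semistability is the same as $\mu$-stability. We will use the following remark, which is proved by passing to double duals:
\begin{itemize}
\item[$(*)$] a torsion-free sheaf of rank $k$ with $c_1\le0$ that contains $\calo^{\oplus k}$ is equal to it.
\end{itemize}

\subsection{The case \texorpdfstring{$c_1=1$}{c1=1}}

\begin{lemma}\label{lem:gg}
Let $G$ be a $B$-linearized $\mu$-stable sheaf of rank $r$ with $c_1=1$, having a nonzero section that vanishes at $q$. Then there is a $B$-stable subspace $V\subset H^0(G)$ of dimension $r$ such that $V\otimes\calo\to G$ is injective, with determinant $x_0$.
\end{lemma}

\begin{proof}
Let $A\subset G$ be the saturation of the subsheaf generated by $H^0(G)$. If $A\ne G$, then $c_1(A)\le0$, so $A$ is trivial by $(*)$. As $G/A$ is locally free at $q$, no nonzero section could vanish there. Hence $A=G$.

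Choose a basis $s_1,s_2,\dots$ of $H^0(G)$ adapted to a $B$-stable flag. If $s_1,\dots,s_k$ are generically independent and $k<r$, then they span a saturated subsheaf $\calo^{\oplus k}$, again by $(*)$. Since $A=G$, the section $s_{k+1}$ exists, and it is not a section of this subsheaf. By induction, $s_1,\dots,s_r$ are generically independent. Their determinant is a linear form with $B$-invariant zero locus, so it is a multiple of $x_0$.
\end{proof}

\begin{theorem}\label{thm:plus}
If $c_1(v)=1$ and $\calg_{\p n}(v)$ is non-empty, then it is rationally chain connected.
\end{theorem}

\begin{proof}
Let $E$ be terminal of class $v$ and rank $r$. By Theorem \ref{thm:general} and Lemma \ref{lem:gg}, it contains $\calo^{\oplus r}$. The quotient has no nonzero subsheaf supported in codimension $\ge2$, by $(*)$, and it has multiplicity $1$ along $H$. So it is $\mathcal I_{Z|H}(k)$, where $Z\subset H$ has codimension at least $3$ in $\p n$. The integer $k$ and the Hilbert polynomial of $Z$ are determined by $v$.

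Because of the codimension of $Z$, we have $\Ext^1(\mathcal I_{Z|H}(k),\calo)=\Ext^1(\calo_H(k),\calo)$. Hence $E=\ker(R_f\to\calo_Z(k))$, where $R_f$ is the extension of $\calo_H(k)$ by $\calo^{\oplus r}$ with some class $f$. The torsion of $R_f$ embeds both in $\calo_H(k)$ and in $\calo_Z(k)$, so it vanishes. Thus $R_f$ is $\mu$-stable.

Conversely, the classes $f$ with $R_f$ stable form an open subset of a vector space, and each of them gives a stable kernel for every $Z$ in the Hilbert scheme of $H$. That Hilbert scheme is rationally chain connected \cite{Har66}. So all terminal sheaves lie in one chain class, and Proposition \ref{prop:exist} concludes the proof.
\end{proof}

\subsection{The case \texorpdfstring{$c_1=-1$}{c1=-1}}

\begin{proposition}\label{prop:minus}
A terminal sheaf $E$ on $\p n$ of rank $r\ge2$ with $c_1=-1$ is the kernel of a surjection $\calo^{\oplus r}\to Q$, where $Q$ is an $\calo_H$-module that is invertible on $H\setminus\Lambda$.
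\end{proposition}

\begin{proof}
Theorem \ref{thm:general} and Lemma \ref{lem:gg}, with $G=E^\vee$, give a $B$-equivariant inclusion $E\subset W\otimes\calo$ with determinant $x_0$, where now $W=V^\vee$. Outside $\Lambda$, the cokernel $Q$ is a line bundle on $H$. We must prove that $x_0Q=0$.

By stability, $W$ injects into $H^0(H\setminus\Lambda,Q)$. Since $\lambda$ fixes $H$ pointwise, $W$ is concentrated in a single $x_0$-degree. Consider the operators
\[
\zeta_k=\frac{x_0}{k!}\,\frac{\partial^k}{\partial x_1^k}\quad\text{on } W\otimes S,\qquad\text{which satisfy}\quad \zeta_{k+1}x_1-x_1\zeta_{k+1}=\zeta_k .
\]
We claim that they preserve the submodule $N=\bigoplus_l H^0(E(l))$. This is clear for $k=0$; assume it for $k$. For $i\ge2$, apply Lemma \ref{lem:xi} to $\delta=x_i^k\zeta_k$. The map $\xi-x_i^k\zeta_{k+1}\colon N\to W\otimes S$ is $S$-linear, of degree $0$ and of $x_0$-degree $1$. After inverting $x_0$, it becomes an element of $\End(W)\otimes\kappa[x_1/x_0,\dots,x_n/x_0]$, where all $x_0$-degrees are $\le0$. So it vanishes, and $x_i^k\zeta_{k+1}N\subset N$ for all $i\ge2$. The images of the elements of $\zeta_{k+1}N$ in twists of $Q$ are therefore supported at $L\cap H=\{q\}$, hence zero. This proves the claim.

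Let $w\in\ker(W\to Q(q))$. For $l\gg0$ there is $s\in H^0(E(l))$ in which $x_1^l$ has coefficient $w$, and then $x_0w=\zeta_ls\in N$. The subspace $W'=\{w\mid x_0w\in N\}$ is $B$-stable, so it contains the hyperplane $\ker(W\to Q(y))$ for every $y\in H\setminus\Lambda$. These hyperplanes are not all equal, since $r\ge2$ and $W$ injects into $H^0(H\setminus\Lambda,Q)$. Hence $W'=W$.
\end{proof}

\subsection{The case \texorpdfstring{$c_1=0$}{c1=0}}

From here on, $n=3$.

\begin{proposition}\label{prop:zero}
A terminal sheaf $E$ on $\p3$ of rank $r$ with $c_1=0$ is the kernel of a surjection $\calo^{\oplus r}\to T$, where $T$ is an $\calo_H$-module whose support does not contain $q$.
\end{proposition}

\begin{proof}
We may assume that $E\not\simeq\calo$, and we use the notation of Section \ref{subsec:proj}. By Proposition \ref{prop:balanced}, $E$ is trivial on $L$ and on a general line through $q$. So $\caln=\calv[-1]$ for a sheaf $\calv$ on $P$ that vanishes near $o$. Moreover, no nonzero section of $E$ or $E^\vee$ vanishes at $q$. By Lemma \ref{lem:proj}, $x_0\calv=0$. Thus $\calv$ is a sheaf on the line $\p1=\{x_0=0\}\subset P$. We decompose $\calv=\bigoplus\calv_j$ and $W=\bigoplus W_j$ by $x_0$-degree. The same lemma gives
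\begin{equation}\label{eq:nohom}
\Hom(\calv_j(-1),\calv_{j+1})=0\quad\text{for all }j .
\end{equation}
The triangles \eqref{eq:tri1} and \eqref{eq:tri2} show that $P_E=rP_\calo-P_\calv$. So stability forces $H^0(E)=0$, and by \eqref{eq:tri1} the map $I$ embeds each $W_j$ in $H^0(\calv_j)$.

We show that $J=0$. The class $J$ is that of an extension of $\calv(-1)$ by $W\otimes\calo_P$. Multiplication by $x_0$ on such extensions gives the standard isomorphism
\[
\Ext^1_P(\calv(-1),W\otimes\calo_P)\simeq\Hom(\calv,W\otimes\calo_{\p1}(2)).
\]
The image $\bar J$ of $J$ maps $\calv_j$ to $W_{j+1}\otimes\calo(2)$. Since $IJ=0$, the pushout of the extension along $I$ splits, so $I\bar J=0$. Suppose that $\bar J\ne0$. Then it is nonzero on a summand $\calo(e)$ of some $\calv_j$, with $e\le2$. In particular $W_{j+1}\ne0$, so $H^0(\calv_{j+1})\ne0$. If $e\le1$, then $H^0(\calv_{j+1}(1-e))\ne0$, contradicting \eqref{eq:nohom}. If $e=2$, then $\bar J$ is given on this summand by a nonzero vector $w\in W_{j+1}$ with $I(w)=0$, which is also impossible.

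Hence $\pi^*(\ev)\circ u=-zJ=0$, and $\pi^*(\ev)$ factors through a map $F\to W\otimes\calo_Y$. This is an isomorphism over $o$, where $\caln$ vanishes. It descends to an inclusion $E\subset W\otimes\calo_{\p3}$ whose cokernel $T$ is supported away from $L$. Since $R\pi_*\calo(-D)=0$, we get $\pi_*T\simeq\calv$. As $\pi$ is finite on the support of $T$, it follows that $x_0T=0$.
\end{proof}

\section{Planar systems}\label{sec:planar}

It remains to connect the sheaves found in Propositions \ref{prop:minus} and \ref{prop:zero}. We encode them by linear systems on plane curves and sort these by the splitting type of a pushforward to $\p1$, as is done in the Brill--Noether theory of plane curves \cite{LV}. We fix a class $v$ on $\p3$ of rank $r\ge2$ with $c_1=-\epsilon$, where $\epsilon\in\{0,1\}$, and we put $m=r-\epsilon$.

\subsection{Systems and their kernels}

A \emph{planar system} is a triple $\bT=(T,I,\theta)$. Here $T$ is a coherent sheaf on $H$ whose support does not contain $q$, the map $I\colon\kappa^m\to H^0(T)$ is linear, and $\theta\in\Ext^1_H(T,\calo_H^{\oplus\epsilon})$. Let
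\[
0\longrightarrow\calo_H^{\oplus\epsilon}\longrightarrow Q\longrightarrow T\longrightarrow0
\]
be the extension with class $\theta$. Since $H^1(\calo_H)=0$, we can lift $I$ and obtain a map from $W=\kappa^\epsilon\oplus\kappa^m$ to $H^0(Q)$, unique up to an automorphism of $W$. Define
\[
K(\bT)=\ker(W\otimes\calo_{\p3}\to Q).
\]
By Propositions \ref{prop:exist}, \ref{prop:minus} and \ref{prop:zero}, every chain class of $\calg(v)$ contains a sheaf $K(\bT)$ such that $I$ generates $T$. (For $\epsilon=1$, divide $Q$ by a vector of $W$ that generates it at $q$.) The polynomial $P_T(t)=dt+\chi_0$ of such a system is determined by $v$.

A saturated subsheaf of $W\otimes\calo$ has $c_1\le0$, with equality only if it is $W'\otimes\calo$ for a subspace $W'$. This gives a criterion for a subsheaf $E\subset W\otimes\calo$ of class $v$. Write $\langle W'\rangle$ for the image of $W'\otimes\calo$ in $(W\otimes\calo)/E$. Then $E$ is semistable if and only if every nonzero $W'\subset W$ satisfies
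\begin{equation}\label{eq:crit}
\frac{P_{\langle W'\rangle}}{\dim W'}\ge\frac{dt+\chi_0}{r}\quad\text{if }\epsilon=0,\qquad\qquad \dim\operatorname{Supp}\langle W'\rangle=2\quad\text{if }\epsilon=1 .
\end{equation}

Project $H\setminus\{q\}$ to $\p1=\Proj\kappa[x_2,x_3]$. By the spectral correspondence \cite{BNR}, a sheaf $T$ as above is the same as its pushforward $\calv$ together with a map $b\colon\calv\to\calv(1)$, which is multiplication by $x_1$. Serre duality gives $\Ext^1_H(T,\calo_H)=H^1(\calv(-3))^\vee=\Hom(\calv,\calo(1))$. So the systems with a given $\calv$ form a flat family over the vector space
\[
\A(\calv)=\Hom(\calv,\calv(1))\oplus H^0(\calv)^{\oplus m}\oplus\Hom(\calv,\calo(1))^{\oplus\epsilon}.
\]
When $P_\calv=dt+\chi_0$, let $\A^{ss}(\calv)$ be the open subset where $I$ generates $T$ and $K(\bT)$ is semistable. Its image in $\calg(v)$ lies in a single chain class. In the next two subsections we assume that $d\ge1$.

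\subsection{Systems on integral curves}

\begin{definition}
A system is \emph{integral} if $T$ is a torsion-free sheaf of rank $1$ on an integral curve of degree $d$, $\chi(T)\le\chi_0$, the map $I$ is injective, and $\theta\ne0$ when $\epsilon=1$.
\end{definition}

We do not require $I$ to generate $T$.

\begin{lemma}\label{lem:gamma}
If $\bT$ is integral, then $K(\bT)$ has subsheaves of finite colength with class $v$. They are semistable and lie in a single chain class $\gamma(\bT)$. This class is constant in flat families of integral systems over $\A^1$.
\end{lemma}

\begin{proof}
The subsheaf of $T$ generated by $I$ has degree $d$ and Euler characteristic at most $\chi_0$, so the required subsheaves exist. If $\epsilon=0$, every nonzero vector of $W$ generates a sheaf of degree $d$. If $\epsilon=1$, then $Q$ is torsion-free on $H$. Indeed, its torsion would be a subsheaf of finite colength in $T$ on which $\theta$ vanishes, whereas $\Ext^1_H(-,\calo_H)$ is zero on sheaves of finite length. In both cases \eqref{eq:crit} holds, and Lemma \ref{lem:rcc}(2) gives a single chain class.

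For a family $\bT_c$, let $\mathcal K$ be the kernel of $W\otimes\calo\to\mathcal Q$ on $\p3\times\A^1$. The kernel and the image are flat, being subsheaves of flat sheaves over a smooth curve. Each fibre $\mathcal K_c$ has finite colength in $K(\bT_c)$, with equality for general $c$. Imposing a fixed linear condition on $W$ at the right number of fixed points outside $H$ gives a flat family of class $v$. Its member at $c$ lies in $\gamma(\bT_c)$.
\end{proof}

For a sequence $e=(e_1\ge\dots\ge e_d)$, write $\calo(e)=\bigoplus\calo_{\p1}(e_i)$. We call $e$ \emph{gapless} if $e_i-e_{i+1}\le1$ for $i<d$. For such $e$, read indices modulo $d$ and choose monomials $f_i$ of degree $e_{i+1}+1-e_i\geq 0$ with product $x_2x_3^{d-1}$. Let $b$ have the components $f_i\colon\calo(e_i)\to\calo(e_{i+1}+1)$ and no others. The resulting sheaf $T_e$ is torsion-free of rank $1$ on the integral rational curve
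\[
\det(x_1-b)=x_1^d-x_2x_3^{d-1}=0 .
\]
In particular, a general $b$ on $\calo(e)$ defines an integral curve.

Suppose that $e'$ is gapless and obtained by lowering one entry of $e$ by $1$. Then $T_e$ has a subsheaf of colength $1$ with pushforward $\calo(e')$. Indeed, we may assume that the lowered entry $e_i$ is the last one with its value. Then $f_{i-1}$ has positive degree, and we replace $\calo(e_i)$ by $y\,\calo(e_i-1)$, for a linear factor $y$ of $f_{i-1}$.

We call $e$ \emph{admissible} if it is gapless and
\[
h^0(\calo(e))\ge m,\qquad \chi(\calo(e))\le\chi_0,\qquad e_d\le1\ \text{ when }\epsilon=1 .
\]
In that case, the integral systems form a non-empty open subset of $\A(\calo(e))$. The proof of Lemma \ref{lem:gamma} applies equally over open subsets of lines, so they all define the same chain class $\gamma(e)$.

\begin{proposition}\label{prop:types}
The class $\gamma(e)$ does not depend on the admissible sequence $e$.
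\end{proposition}

\begin{proof}
We have $\gamma(e)=\gamma(e')$ for admissible $e,e'$ in the following two situations.

(a) \emph{The sequence $e'$ is obtained by lowering one entry of $e$.} Take $T'\subset T_e$ of type $e'$ as above. Choose $I$ injective with values in $H^0(T')$, and restrict $\theta$ from $T_e$ to $T'$. The two integral systems have the same kernel.

(b) \emph{Both are obtained by lowering one entry of a gapless $e^+$, with $h^0(\calo(e^+))>m$ and with $e^+_d\le1$ when $\epsilon=1$.} Consider the pairs formed by a subsheaf $T\subset T_{e^+}$ of colength $1$ and an $m$-dimensional subspace of $H^0(T)$. The support of $T_{e^+}$ is rational, and every such $T$ has $h^0(T)\ge m$. So these pairs form a rationally chain connected scheme, by two applications of Lemma \ref{lem:rcc}(1). With $\theta$ restricted from $T_{e^+}$, they are integral systems, and both types $e$ and $e'$ occur. Now apply Lemma \ref{lem:gamma}.

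Call $e$ \emph{standard} if it is gapless and $e_i=e_{i+1}$ for at most one $i<d$. Let $e$ be admissible and not standard, and let $a\ge a'$ be its largest and smallest repeated values. If $a'<0$, lower one entry $a'$. This is a move of type (a), and it decreases $\chi$. If $a'\ge0$, raise one entry $a$ to get $e^+$, in which $a'$ is still repeated, and then lower one entry $a'$. This is a move of type (b), which preserves $h^0$ and $\chi$ and increases $\sum e_i^2$. There are finitely many admissible sequences, so we reach a standard one.

The standard sequences form a single chain. The next one is obtained by lowering a repeated entry, or the first entry if none is repeated. Each inequality defining admissibility is monotone along this chain. So its admissible members form an interval, and (a) finishes the proof.
\end{proof}

\subsection{Closing the gaps}

Write $\calv=\calo(e)\oplus\calv_{\rm tor}$, with $\calv_{\rm tor}$ of finite length.

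\begin{lemma}\label{lem:gap}
Suppose that $\A^{ss}(\calv)\ne\emptyset$ and that $e$ is not gapless. Then there is a sheaf $\calv^-$, obtained by replacing $\calo(e_1)$ with the sum of $\calo(e_1-1)$ and a sheaf of length $1$, such that $\A^{ss}(\calv^-)$ is non-empty and maps to the same chain class as $\A^{ss}(\calv)$.
\end{lemma}

\begin{proof}
Let $k$ be the last index with $e_k-e_{k+1}\ge2$, and put $a=e_{k+1}$. Take a general system $(T,I,\theta)$ in $\A^{ss}(\calv)$. Every $b$ preserves $\bigoplus_{i\le k}\calo(e_i)\oplus\calv_{\rm tor}$, so there is an exact sequence
\[
0\longrightarrow T'\longrightarrow T\longrightarrow T''\longrightarrow0 .
\]
Here $T''$ has the gapless type $(e_{k+1},\dots,e_d)$, so it has rank $1$ on an integral curve $C$. As $T''$ is generated by sections, $a\ge0$. Thus $e_k\ge2$, and $\theta$ comes from $T''$. Also $m\ge2$, because the structure sheaf of a plane curve has gapless type.

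\emph{The new system.} Choose general lines $L_1,\dots,L_k\subset H$ and a general point $y\in L_1$. Choose a sheaf $T_0$ with pushforward $\calv_{\rm tor}$ that is a sum of cyclic sheaves at distinct points outside $C\cup\bigcup L_i$. Put
\[
T^\flat=\calo_{L_1}(e_1-1)\oplus\calo_y\oplus\bigoplus_{i=2}^k\calo_{L_i}(e_i)\oplus T_0 ,
\]
so that $P_{T^\flat}=P_{T'}$. Define a system $\bT^-$ on $T^\flat\oplus T''$ by keeping the sections and the class $\theta$ on $T''$, and taking a general map $\kappa^m\to H^0(T^\flat)$. The fibres of $T^\flat\oplus T''$ have dimension at most $1$, except at finitely many points where they have dimension $2$. Since $m\ge2$, the sections generate. For the same reason, a subspace of $\kappa^m$ of dimension at least $2$, fixed in advance, generates $T^\flat$. A fixed line generates $\calo_{\bigcup L_i}\oplus T_0$.

\emph{Semistability.} If $\epsilon=1$, condition \eqref{eq:crit} depends only on the data on $T''$, so it holds for $\bT^-$. Assume that $\epsilon=0$, and let $W_0=\ker(W\to H^0(T''))$. Condition \eqref{eq:crit} for the old system gives $\dim W_0\le rk/d$. Hence
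\[
r(d-k)/d\le\operatorname{codim}W_0\le h^0(T'')\le(a+1)(d-k).
\]
So each line bundle summand of $T^\flat$ has at least $a+2>r/d$ independent sections.

Let $W'\subset W$ be a nonzero proper subspace. Let $\Sigma$ be the union of the components of $C\cup\bigcup L_i$ along which $W'$ vanishes generically. The inequality \eqref{eq:crit} is strict in its leading term if $\operatorname{codim}W'>r\deg\Sigma/d$. This holds if $\Sigma$ is empty. It also holds if $\Sigma$ contains some $L_i$: by generality, the vanishing conditions on the different components are independent, as they have a nonzero solution. If $\Sigma=C$, it holds unless $W'=W_0$.

It remains to check that $W_0$ generates a sheaf with at least as large a Hilbert polynomial in the new system as in the old. If $\dim W_0\ge2$, it generates all of $T^\flat$, and we are done. If $\dim W_0=1$, it generates $\calo_{\bigcup L_i}\oplus T_0$. In the old system it generates a cyclic subsheaf of $T'$. That subsheaf is an extension of the structure sheaf of a plane curve of degree at most $k$ by a sheaf of length at most that of $T_0$. This proves that $K(\bT^-)$ is semistable.

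\emph{The deformation.} The sheaf $\calo_{L_1}(e_1-1)\oplus\calo_y$ deforms to $\calo_{L_1}(e_1)$ along a line of extension classes. It has no $H^1$, so its sections extend. We obtain a family of systems over $\A^1$ through $\bT^-$, and by openness its general member lies in $\A^{ss}(\calv)$.
\end{proof}

\subsection{Connectedness}

\begin{theorem}\label{thm:main}
If $v$ has rank $r\ge2$ and $c_1(v)\in\{0,-1\}$, and $\calg_{\p3}(v)$ is non-empty, then it is rationally chain connected.
\end{theorem}

\begin{proof}
Every chain class contains the image of some non-empty $\A^{ss}(\calv)$.

Suppose that $d\ge1$. Each application of Lemma \ref{lem:gap} lowers $\sum e_i$, and only entries $\ge2$ are lowered. So we may assume that $e$ is gapless. Take a general system $\bT$ in $\A^{ss}(\calv)$, and let $\overline\bT$ be its quotient by the maximal subsheaf of finite length. Its support is integral. By \eqref{eq:crit}, its sections are independent, and $\theta\ne0$ when $\epsilon=1$. So $\overline\bT$ is integral and $e$ is admissible. Since $K(\bT)$ has finite colength in $K(\overline\bT)$, the given chain class is $\gamma(e)$. By Proposition \ref{prop:types}, there is only one chain class.

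Suppose that $d=0$. Then $\epsilon=0$, by \eqref{eq:crit}. Given two systems, choose an affine plane in $H$ containing both supports. Each system is then a pair of commuting matrices $X_1,X_2$ of size $\chi_0$, together with $r$ vectors. For fixed $X_1$, the remaining data form a vector space, and every matrix commutes with a cyclic matrix. So, within a chain class, we may assume that $X_2$ is cyclic. Then $X_1$ is a polynomial in $X_2$ of degree less than $\chi_0$. The matrix $X_2$, this polynomial and the $r$ vectors range over an open subset of an affine space, so again there is only one chain class.
\end{proof}

Twisting by $\calo(1)$ adds $r$ to $c_1$ and does not change the moduli space. Hence Theorems \ref{thm:plus} and \ref{thm:main} prove Main Theorem 1.

\section{Examples in low rank}\label{sec:ex}

We end by comparing the construction with known results. Let $d=c_2\ge2$. If $\calg_{\p3}(v)$ is non-empty, the proof above produces an admissible standard sequence. So $\chi_0$ is at least the Euler characteristic of the lowest standard sequence with $m$ sections.

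\subsection{Rank 2 with \texorpdfstring{$c_1=-1$}{c1=-1}}
Here $m=1$, and Riemann--Roch gives $c_3=3d-2\chi_0$. The lowest sequence is $(0,-1,\dots,1-d)$, the type of $\calo_C$ for a plane curve $C$. We obtain $c_3\le c_2^2$.

\subsection{Rank 2 with \texorpdfstring{$c_1=0$}{c1=0}}
Here $m=2$ and $c_3=4d-2\chi_0$. The lowest sequence is $(0,0,-1,\dots,2-d)$, the type of the pencil cut out on $C$ by the lines through one of its points. We obtain $c_3\le c_2^2-c_2+2$. This bound and the previous one are the sharp bounds of \cite{Har80,Sch1}.

\subsection{Rank 3 with \texorpdfstring{$c_1=0$}{c1=0}}
Here $m=3$, and again $c_3=4d-2\chi_0$. The lowest sequence is $(1,0,\dots,2-d)$, the type of $\calo_C(1)$. We obtain $c_3\le c_2^2-c_2$, in agreement with \cite{Sch2}. By Theorem \ref{thm:main}, every semistable sheaf of rank $3$ with $c_1=0$ and $c_2=d$ is joined by a chain of rational curves to a subsheaf of finite colength of
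\[
\ker\big(\calo_{\p3}^{\oplus3}\xrightarrow{(x_1,x_2,x_3)}\calo_C(1)\big),
\]
where $C\subset H$ is a smooth curve of degree $d$.

\end{document}
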